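\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\d{\partial}
\def\A{\mathcal A}\def\H{\mathcal H}\def\X{\mathcal X}\def\O{\mathcal O}
\def\u{\mathbf u}\def\v{\mathbf v}\def\tu{\tilde{\mathbf u}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title{The Pinch-off of Planar Jets in an Ambient Fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
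\keywords{Jet flow, vortex sheet, surface tension, splash singularity, Dirichlet--Neumann operator.}

\begin{abstract}
We consider a planar jet of ideal fluid moving through a second ideal fluid, with surface tension on the interfaces. For every density ratio and every relative velocity we construct $C^\infty$ solutions whose two interfaces collide in finite time. The width of the neck vanishes like $(T-t)^{2q}$, where $q\ge4$ is any integer. The velocity stays bounded, and the interfaces stay bounded in $W^{4,p}$ for $p<q/2$.

Thus vortex sheets with surface tension do form splash singularities. The interfaces are almost as regular as those for which Fefferman--Ionescu--Lie and Coutand--Shkoller excluded a splash.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rayleigh's paper of 1879 \cite{Ra} names two causes for the instability of a jet: the capillary force, and the motion of the jet relative to the fluid around it. For the circular jet in vacuum, the Cauchy problem was solved by Huang and Karakhanyan \cite{HK} and by Yang \cite{Y}, and nonlinear instability was proved by Shao and Yang \cite{SY}. These results apply while the thickness of the jet is bounded below. The question behind them is whether the equations allow a jet to break.

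We answer this question for a planar jet surrounded by a second fluid. Here two vortex sheets have to collide and expel the fluid between them. Surface tension opposes the thinning, and the theorems of \cite{FIL,CS2} forbid such collisions for sufficiently regular interfaces. We show that they nevertheless occur from smooth data.

The jet has density $1$ and occupies $|y|<\eta(t,x)$, where $x\in\T=\R/2\pi\mathbb Z$. The ambient fluid has density $\rho>0$. Both flows are irrotational and symmetric about $y=0$, so it suffices to consider $\Omega^-=\{0<y<\eta\}$, $\Omega^+=\{y>\eta\}$ and $\Gamma=\{y=\eta\}$. Write $\jump f=f^--\rho f^+$. With the surface tension normalized to $1$, the potentials satisfy
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\Delta\phi^\pm=0&&\text{in }\Omega^\pm,\\
&\eta_t=\phi^\pm_y-\eta_x\phi^\pm_x&&\text{on }\Gamma,\\
&\jump{\phi_t+\tfrac12|\nabla\phi|^2}+g\eta=\H(\eta):=\d_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}&&\text{on }\Gamma,\\
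&\phi^-_y=0&&\text{on }\{y=0\}.
\end{aligned}\right.
\end{equation}
The functions $\phi^\pm-U^\pm x$ are periodic, and $\nabla\phi^+\to(U^+,0)$ as $y\to\infty$. Thus $U^--U^+$ is the mean velocity of the jet relative to its surroundings. For the jet $g=0$. For $g\ne0$ the system describes internal waves under gravity over the flat bottom $y=0$.

Let $\psi^\pm=\phi^\pm|_\Gamma$ and $\psi=\jump\psi$, and regard $\psi$ as defined up to a constant. The pair $\u=(\eta,\psi)$ determines both velocity fields, and \eqref{euler} becomes the Zakharov system $\d_t\u=\X(\u)$:
\begin{equation}\label{zak}
\eta_t=G[\eta]\psi,\qquad \psi_t=\H(\eta)-g\eta-\jump{\mathcal Q},\qquad
\mathcal Q^\pm=\frac{(\psi^\pm_x)^2}2-\frac{(G[\eta]\psi+\eta_x\psi_x^\pm)^2}{2(1+\eta_x^2)}.
\end{equation}
Here $(V^\pm,B^\pm)=\nabla\phi^\pm|_\Gamma$, and $G[\eta]\psi=B^\pm-\eta_xV^\pm$ is the two-fluid Dirichlet--Neumann (DN) operator.

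\subsection{Main results}
Away from the pinch point the final state may be prescribed. Let $(\eta_*,\psi_*)$ satisfy:
\begin{itemize}
\item[\textbf{(A1)}] $\eta_*$ and $\psi_*-(U^--\rho U^+)x$ belong to $C^\infty(\T)$;
\item[\textbf{(A2)}] $\eta_*>0$ on $\T\setminus\{0\}$, and $(\eta_*,\psi_*)=(x^2,0)$ near $x=0$.
\end{itemize}

\begin{theorem}[Pinch-off]\label{main}
Let $\rho>0$, $g,U^\pm\in\R$ and $\delta>0$, let $q\ge4$ be an integer, and assume \textup{(A1)--(A2)}. There are $T>0$ and a $C^\infty$ solution of \eqref{zak} on $[0,T)$, with $\eta>0$, such that:
\begin{enumerate}
\item[(i)] $\eta(t,x)=\big((T-t)^{2q}+x^2\big)(1+o(1))$ as $(t,x)\to(T,0)$.
\item[(ii)] As $t\to T$ the solution converges in $C^\infty_{\rm loc}(\T\setminus\{0\})$. The limit has positive thickness for $x\neq0$, and it equals $(\eta_*,\psi_*)$ for $\delta\le|x|\le\pi$.
\item[(iii)] For $1\le p<q/2$ and $0<\alpha<1-2/q$,
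\[
\sup_{0\le t<T}\Big(\|\eta\|_{W^{4,p}(\T)}+\|\nabla\phi^+\|_{C^{2,\alpha}(\overline{\Omega^+})}+\|\nabla\phi^-\|_{L^\infty(\Omega^-)}\Big)<\infty .
\]
\item[(iv)] $(T-t)\,\d_xV^-(t,0)\to2q$ as $t\to T$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $g=0$ the sheets $y=\pm\eta$ collide at time $T$, and the jet becomes a chain of drops. The case $\rho=1$ is the classical vortex sheet problem with surface tension. For $g\ne0$ an internal wave touches the bottom. The solutions are special ones: we claim neither stability nor that they start near the uniform jet.
\end{remark}

The proof has three ingredients.
\begin{itemize}
\item[$\mathbf 1^\circ$] A thin jet obeys approximately $\eta_t+(\eta\varphi_x)_x=0$ and $\varphi_t+\frac12\varphi_x^2=\eta_{xx}$. The neck $\eta=a(t)+x^2$ expels fluid with velocity $-\dot ax/(a+x^2)$. If $a$ vanishes to high order, the pressure that drives this flow tends to zero, so the interface hardly has to deform. The neck is closed by capillary waves in the zone $|x|\sim T-t$. We match the two regions to all orders.
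\item[$\mathbf 2^\circ$] Each correction near the neck alters the final state. Through the ambient fluid this changes the flow at the neck \emph{at all lower orders}, so an expansion cannot be built order by order. We treat the Taylor coefficients of the incoming ambient flow as infinitely many parameters and determine them by a fixed point argument.
\item[$\mathbf 3^\circ$] Errors grow at a rate of at most $C/(T-t)$, in spite of the degenerate geometry and the shear. An approximate solution of infinite order can therefore be corrected to an exact one.
\end{itemize}

\subsection{Splash singularities}
For water waves, Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{C1,C2} and Coutand and Shkoller \cite{CS1} proved that the free surface can touch itself. The region that closes is then a vacuum. The same is true of the collapsing cavities of Luo and Yang \cite{LY}. Self-similar corner formation for one fluid with surface tension was recently obtained in \cite{CCGGP}.

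When the gap contains a fluid, Fefferman, Ionescu and Lie \cite{FIL} and Coutand and Shkoller \cite{CS2} proved that there is no splash. Both papers assume that four derivatives of the interface stay bounded, and that the velocity on the other side stays regular. See \cite{GG} for related results on contact with a bottom. By Theorem \ref{main}(iii), a splash is possible with four derivatives bounded in $L^p$, for any given $p<\infty$.

In the positive direction, C\'ordoba, Enciso and Grubic \cite{CEG} found stationary self-touching interfaces. For certain rotational data Coutand \cite{Co} proved an alternative between contact and blow-up of a norm. To our knowledge, no collision of two-fluid Euler interfaces had been constructed from smooth data.

\subsection{Historic remarks}
Local well-posedness of two-fluid problems with surface tension is studied in \cite{Am,SZ,L2}. Hou, Lowengrub and Shelley \cite{HLS} observed numerically that such vortex sheets pinch. Pugh and Shelley \cite{PS} studied the phenomenon in thin jet models, and Burton and Taborek \cite{BT} computed it for one fluid. In those computations the curvature becomes singular, so the local mechanism differs from ours. Parabolic necks appear in the formal asymptotics of lubrication equations \cite{ABB}.

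Solving backwards from the singular time goes back to Merle \cite{Me}. Approximate blow-up solutions of high order, matched across several regions, were used by Krieger, Schlag and Tataru \cite{KST} and by Perelman \cite{Pe}. We organize the expansions in the manner of Melrose, as explained in \cite{Gr}. The estimates of high derivatives follow the scheme of \cite{AM,ABZ}, as does \cite{HK}.

\subsection{Organization of paper}
Section \ref{s:DN} studies the DN operator, including the case of a pinched interface. Section \ref{s:loc} constructs approximate solutions near the pinch point, and Section \ref{s:match} matches one of them to the ambient flow. Section \ref{s:est} contains the a priori estimates. Theorem \ref{main} is proved in Section \ref{s:cauchy}.

The system is invariant under $(t,\psi,U^\pm)\mapsto(T-t,-\psi,-U^\pm)$. \emph{From now on time is reversed}, so the jet is pinched at $t=0$ and smooth for small $t>0$. A function is $O(t^\infty)$ if it and all its derivatives are $O(t^n)$ for every $n$. We fix $\theta\in C_c^\infty(-2,2)$ with $\theta=1$ on $[-1,1]$.

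\section{DN operator for two fluids}\label{s:DN}

The main result of this section is Proposition \ref{static}, which solves the transmission problem when the interface touches the axis.

\subsection{Construction and polynomial bounds}
Let $\Theta$ be the stream function, so that $\nabla\phi^\pm=(\Theta_y,-\Theta_x)$. It vanishes on the axis, $\nabla(\Theta-U^+y)\in L^2$, and
\begin{equation}\label{weak}
\int_{\Omega^-}\nabla\Theta\cdot\nabla f+\rho\int_{\Omega^+}\nabla\Theta\cdot\nabla f=\int_\T\psi_x\,f(x,\eta(x))\,dx,\qquad f\in C_c^\infty(\T\times(0,\infty)).
\end{equation}
By the Lax--Milgram theorem this determines $\Theta$ from $(\eta,\psi)$. The functions $w=\phi^-+i\Theta$ and $W=\phi^++i\Theta$ are holomorphic in $z=x+iy$, and $w$ is real on the axis. When they are evaluated at $Z=x+i\eta$, the system \eqref{euler} reads
\begin{equation}\label{cx}
\begin{gathered}
\eta_t+\d_x\big(\Im w(t,Z)\big)=0,\qquad \Im(W-w)=0,\\
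\Re(w_t-\rho W_t)+\tfrac12|w'|^2-\tfrac\rho2|W'|^2+g\eta-\H(\eta)=0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{poly}
Let $k\ge0$ be an integer and $\Lambda\ge2$. Assume $\eta\ge\Lambda^{-1}$ and $\|\eta\|_{H^{k+3}}+\|\psi_x\|_{H^{k+2}}\le\Lambda$.
\begin{enumerate}
\item[(a)] The maps $(\eta,\psi)\mapsto V^\pm,B^\pm\in H^k$ are smooth. They and each of their derivatives are bounded by $C\Lambda^C$.
\item[(b)] Let $\tilde w,\tilde W$ be smooth on $\overline{\Omega^-},\overline{\Omega^+}$, with the same periods as $w,W$. Suppose that $\tilde w$ is real on the axis, that $\tilde W-U^+z$ is bounded and holomorphic for $y>C\Lambda$, and that $\Re(\tilde w-\rho\tilde W)=\psi$ on $\Gamma$. If $\bar\d\tilde w$, $\bar\d\tilde W$ and $\Im(\tilde W-\tilde w)|_\Gamma$ have $C^{k+2}$ norm at most $\epsilon$, then the traces of $\nabla(\tilde w-w)$ and $\nabla(\tilde W-W)$ have $H^k$ norm at most $C\Lambda^C\epsilon$.
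\end{enumerate}
\end{lemma}

\begin{proof}
Subtract $U^+y$ from $\Theta$. Flatten $\Omega^-$ by $y=y'\eta$ and $\Omega^+$ by $y=y'+\eta$. The ellipticity constant of \eqref{weak} and the $W^{k+1,\infty}$ norms of its coefficients on each side are then bounded by powers of $\Lambda$. Differentiation in $x$ preserves the form of the problem, so the Lax--Milgram estimate bounds $\d_x^j\nabla\Theta$ in $L^2$ for $j\le k+1$. The equation gives one more derivative in $y'$, and we take traces.

The derivatives of $\Theta$ with respect to $(\eta,\psi)$, and the differences in (b), solve the same problem with a right-hand side. Each estimate multiplies only finitely many of the constants above.
\end{proof}

\subsection{Shape derivative}
Let $G^\pm\ge0$ be the usual DN operators of $\Omega^\pm$, with the Neumann condition on the axis. For a periodic variation $(\zeta,\dot\psi)$ of $(\eta,\psi)$, the variations of $\phi^\pm$ have traces $\Phi^\pm=\dot\psi^\pm-B^\pm\zeta$. Varying the identity $G[\eta]\psi=-\d_x(\Theta|_\Gamma)$ from either side gives Lannes' formula \cite{L1} for the variation $\mathcal N$ of $G[\eta]\psi$:
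\begin{equation}\label{shape}
\mathcal N=G^-\Phi^--(V^-\zeta)_x=-G^+\Phi^+-(V^+\zeta)_x .
\end{equation}
The partial derivatives of $\mathcal Q^\pm$ in $\psi_x^\pm$, $G[\eta]\psi$ and $\eta_x$ are $V^\pm$, $-B^\pm$ and $-B^\pm V^\pm$. Put $\Phi=\Phi^--\rho\Phi^+=\dot\psi-\jump B\zeta$. Along any smooth path $\u(t)$, the equation $\d_t(\zeta,\dot\psi)=d\X(\u)(\zeta,\dot\psi)+(f_1,f_2)$ is therefore equivalent to
\begin{equation}\label{lin}
\zeta_t=\mathcal N+f_1,\qquad \Phi_t=-\mathcal P-\mathfrak a\zeta+f_2-\jump Bf_1,
\end{equation}
where
\[
\mathcal P=\jump{V\Phi_x}-(c\zeta_x)_x,\qquad c=(1+\eta_x^2)^{-3/2},\qquad \mathfrak a=g+\jump{B_t+VB_x}.
\]

\subsection{The transmission problem at a pinched interface}
We represent $\T$ by $|x|\le\pi$. For $\gamma\in\mathbb Z$, let $S^\gamma$ be the Fr\'echet space of smooth functions on $\T\setminus\{0\}$ with
\[
|\d_x^kf|\le C_{k,\epsilon}|x|^{\gamma-k-\epsilon}\qquad\text{for all }k\ge0,\ \epsilon>0.
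\]
A \emph{term of degree $m$} is a function equal to $|x|^mP_\pm(\log|x|)$ for $\pm x>0$, where $P_\pm$ are polynomials. For integers $d$ and $N\ge0$, let $X^d_N$ consist of the sums of an element of $S^{d+N}$ and of terms of degrees $d,\dots,d+N-1$ multiplied by $\theta$.

A sequence converges (is bounded) in $X_N^d$ if its powers of the logarithm are bounded, and its coefficients and remainders converge (are bounded). Because of the loss $\epsilon$, every bounded sequence has a convergent subsequence. Multiplication $X_N^d\times X_N^{d'}\to X_N^{d+d'}$, differentiation $X^d_N\to X_N^{d-1}$ and the inclusion $X_N^{d+1}\subset X^d_N$ are continuous.

Let $\eta_0>0$ on $\T\setminus\{0\}$, with $\eta_0=x^2$ modulo $S^3$ near $0$. Denote its graph by $\Gamma_0$ and the two regions by $\Omega_0^\pm$. We consider periodic holomorphic functions $w$ in $\Omega_0^-$, real on the axis, and $W$ in $\Omega_0^+$, bounded at infinity. They are assumed smooth up to the boundary except at $0$, where each derivative grows at most like a power of $1/|z|$.

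If the trace of such a function on $\Gamma_0$ lies in $S^\gamma$, then its $k$-th derivative is $O(|z|^{\gamma-k-\epsilon})$ in the whole region near $0$. This follows from the Phragm\'en--Lindel\"of principle, after reflecting $w$ in the axis. We then write $w\in S^\gamma$ or $W\in S^\gamma$. Since $\Im w=\int_0^{\eta_0}\Re w'\,dy$ on $\Gamma_0$,
\begin{equation}\label{thin}
w\in S^\gamma\quad\Longrightarrow\quad \Im w|_{\Gamma_0}\in S^{\gamma+1}.
\end{equation}

A term of degree $m$ of $w$ is $(\pm z)^mP_\pm(\log(\pm z))$ for $\pm x>0$, with $P_\pm$ real. A term of $W$ is $z^mP(\log z)$ with $P$ complex, and we call $\Re P(0)$ its \emph{free coefficient}. With these terms, $w,W\in X_N^d$ has the same meaning as before. Each term is the leading term of an explicit function with a complete expansion. For $W$, replace $z$ by $i(1-e^{iz})$. For $w$, work on $0<x<2\pi$ and multiply by a real polynomial that vanishes to high order at the other end.

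\begin{lemma}\label{im}
Let $\mu\in\R$. Taking the imaginary part on $\R\setminus\{0\}$ maps the functions $z^\mu P(\log z)$ onto the real terms of degree $\mu$. The kernel is $\R z^\mu$ if $\mu\in\mathbb Z$, and zero otherwise.
\end{lemma}

\begin{proof}
The values for $x>0$ prescribe $\Im P$. For real $P$, the value at $x=-e^s$ is $|x|^\mu\sin(\pi\mu+\pi\d_s)P(s)$. The claim follows because the sine has simple zeros.
\end{proof}

\begin{proposition}\label{static}
Let $d\le1$ and $N\ge1-d$, and let $\eta_0\in X^2_{\max(N,1)}$ be as above. Let $h_1\in X_N^{d+1}$ and $h_2\in X_N^d$ be real. There is a unique pair $w\in X_N^d$, $W\in X^d_{N+1}$ such that
\begin{equation}\label{tr}
\Im(W-w)=h_1,\qquad \Re(w-\rho W)=h_2\qquad\text{on }\Gamma_0,
\end{equation}
and such that the free coefficients of $W$ take prescribed values in degrees $d\le m\le-1$ and vanish in degree $0$. The coefficients of $w$ and $W$, and the traces
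\[
w,W\in X_N^d,\qquad \Im w\in X_N^{d+1},
\]
depend continuously on $\eta_0$, $h_1$, $h_2$ and the prescribed values.
\end{proposition}

\begin{proof}
\step{Step 1: Removal of terms.} For $d\le\gamma<d+N$ we use three operations, in this order.
\begin{enumerate}
\item Subtract from $W$ an explicit function with leading term $\lambda z^\gamma$, where $\lambda\in\R$.
\item Subtract from $w$ an explicit function of degree $\gamma$ that cancels the term of degree $\gamma$ of $h_2$.
\item Subtract from $W$ an explicit function of degree $\gamma+1$ that cancels the term of degree $\gamma+1$ of $h_1$. It exists by Lemma \ref{im}.
\end{enumerate}
Each operation changes $(h_1,h_2)$ by an element of $X_N^{\gamma+1}\times X_N^\gamma$. We perform them for $\gamma=d,\dots,0$, using (1) to fix the free coefficients. This reduces the problem to data $(h_1,h_2)\in S^2\times S^1$, for which we seek $w,W\in S^1$.

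\step{Step 2: A solution of finite energy.} Solve \eqref{weak} with $h_2$ in place of $\psi$ and with $\Theta=\Theta_0+\mathbf 1_{\Omega_0^+}h_1(x)e^{\eta_0-y}$. Here $\Theta_0$ vanishes on the axis and $\nabla\Theta_0\in L^2$. The Lax--Milgram theorem applies because $\Gamma_0$ is Lipschitz and $h_1',h_2'\in L^2$. Taking harmonic conjugates, with a suitable constant in $w$, we obtain a solution of \eqref{tr}. The function $W$ is periodic because $\nabla\Theta\in L^2$.

Let $\xi_s$ be the flow of $\mathsf X=\sin(x/2)\d_x$ on $[0,2\pi]$. Extend it to $\Omega_0^-$ and $\Omega_0^+$ by
\[
(x,y)\mapsto\Big(\xi_s,\ y\frac{\eta_0(\xi_s)}{\eta_0(x)}\Big),\qquad (x,y)\mapsto\big(\xi_s,\ y+\eta_0(\xi_s)-\eta_0(x)\big).
\]
The Jacobian matrices are smooth in $s$ with values in $L^\infty$. The pull-back of $\Theta$ thus solves a Lax--Milgram problem that depends smoothly on $s$, so its gradient is smooth in $s$ with values in $L^2$. The same follows for $\Re W$. Hence $\mathsf X^k(W|_{\Gamma_0})\in H^{1/2}\subset L^p$ for all $k$ and all $p<\infty$.

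Sobolev's inequality on dyadic intervals now puts this trace in $S^0$. By \eqref{tr} the trace of $w$ is in $S^0$ too. Elliptic estimates on discs of radius comparable to $|z|^2$ give polynomial growth of all derivatives. Therefore $w,W\in S^0$.

\step{Step 3: Expansion.} Suppose that $w,W,h_2\in S^\gamma$ and $h_1\in S^{\gamma+1}$, with $\gamma\ge0$. We claim that
\begin{equation}\label{gain}
W=\lambda z^\gamma\quad\text{modulo }S^{\gamma+1},\qquad\text{for some }\lambda\in\R.
\end{equation}
By \eqref{thin} and \eqref{tr}, $\Im W\in S^{\gamma+1}$ on $\Gamma_0$. Take a disc in $\Omega_0^+$ tangent to $\Gamma_0$ at $0$. The vertical distance between the two curves is $O(x^2)$, so the two traces of $W$ differ by an element of $S^{\gamma+1}$.

Map the disc to a half-plane, fixing $0$, and recover $W$ from $\Im W$ by the Cauchy integral. Use
\[
\frac1{x'-z}=\sum_{k\le\gamma}\frac{z^k}{x'^{\,k+1}}+\frac{z^{\gamma+1}}{x'^{\,\gamma+1}(x'-z)}.
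\]
The Hilbert transform preserves $S^0$ locally, since it is bounded on $L^p$ and commutes with $x\d_x$. So $W$ is a polynomial of degree at most $\gamma$ modulo $S^{\gamma+1}$. As $W\in S^\gamma$ and $\Im W\in S^{\gamma+1}$ on the boundary, \eqref{gain} follows.

For $\gamma=0$ we discard the constant solution $(\rho\lambda,\lambda)$ of the homogeneous problem. Then $w,W\in S^1$ by \eqref{thin} and \eqref{tr}. For $1\le\gamma<d+N$ we perform (1) with the $\lambda$ of \eqref{gain}, and then (2) and (3). This gives $W,h_2\in S^{\gamma+1}$ and $h_1\in S^{\gamma+2}$. By \eqref{thin} and \eqref{tr} again, $w\in S^{\gamma+1}$. At $\gamma=d+N$ we stop after \eqref{gain}.

\step{Step 4: Uniqueness and continuity.} Consider a solution with zero data, and let $m$ be the lowest degree present in $w$ or $W$. Since $\Im w$ has degree at least $m+1$, Lemma \ref{im} shows that the term of degree $m$ of $W$ is $\lambda z^m$. If $\lambda=0$, the second condition in \eqref{tr} removes the term of $w$ as well. Hence $m\ge1$. The solution then has finite energy, and so it vanishes.

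All the estimates above are uniform along a convergent sequence of data. The solutions are therefore bounded. Every subsequential limit solves the limiting problem, and uniqueness gives convergence.
\end{proof}

\begin{remark}\label{formal}
The argument of Step 4 also shows that a formal series solution of \eqref{tr} at the origin is determined by its free coefficients.
\end{remark}

\section{Approximate solutions near the pinch point}\label{s:loc}

The main result of this section is Proposition \ref{local}. It solves \eqref{cx} to infinite order for $|z|<3t^{1/2}$, with a prescribed incoming ambient flow.

\subsection{Classes of functions}
Put
\[
\ell=t^q,\qquad a=\ell^2,\qquad r=\sqrt{x^2+\ell^2},\qquad R=\sqrt{x^2+t^2}.
\]
A function on $\{0<t<t_0,\ |x|<3t^{1/2}\}$ has \emph{order} $(\alpha,\beta)\in\mathbb Z^2$ if
\[
|(t\d_t)^i(r\d_x)^jf|\le C_{ij\epsilon}\,R^{\beta-\epsilon}(r/R)^{(\alpha-\beta)/(q-1)}\qquad\text{for all }i,j\ge0,\ \epsilon>0.
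\]
Up to the loss $\epsilon$, it has size $t^\alpha$ in the \emph{neck} $|x|\lesssim\ell$, size $t^\beta$ in the \emph{wave zone} $|x|\sim t$, and size $|x|^\beta$ beyond. We use three charts.
\begin{enumerate}
\item[I.] For $|x|\le2\ell$ the coordinates are $(t,X)=(t,x/\ell)$. The boundary variable is $t$.
\item[II.] For $\ell\le|x|\le t$ we write $t=uv$ and $|x|=uv^q$. Thus $u^{q-1}=\ell/|x|$ and $v^{q-1}=|x|/t$. Both $u$ and $v$ are boundary variables, and order $(\alpha,\beta)$ means size $v^\alpha u^\beta$.
\item[III.] For $|x|\ge t/2$ the coordinates are $t/|x|$ and $|x|$. Both are boundary variables.
\end{enumerate}

\begin{definition}
A function is \emph{elementary} if, in each chart, it is a polynomial in the logarithms and the inverses of the boundary variables, with coefficients smooth up to the boundary. The inverse of $t/|x|$ in chart \textup{III} is not allowed.

The class $\A^{\alpha,\beta}$ consists of the functions of order $(\alpha,\beta)$ that, for every $n$, differ from an elementary function by a function of order $(n,n)$. For functions of $z$ in the closed upper half-plane we replace $|x|$ by $|z|$. We then use $z/\ell$ in chart \textup I, and $\arg z$ as a further smooth variable in charts \textup{II} and \textup{III}.
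\end{definition}

Orders add under multiplication, and $\d_x$ lowers the order by $(q,1)$. We have $r\in\A^{q,1}$. A smooth function of $(t,x)$ that vanishes to order $n$ at the origin lies in $\A^{n,n}$. A series whose orders tend to $(\infty,\infty)$ has an asymptotic sum, unique modulo $O(t^\infty)$. It is obtained by multiplying the terms by cutoffs $\theta(t/\epsilon_n)$, which preserves holomorphy.

Below, all expansions may be differentiated termwise and contain bounded powers of the logarithm. The symbols $O(v^k)$ and $O(u^k)$ refer to the lowest power that occurs, logarithms being allowed.

A \emph{wave profile of degree $\beta$} is a finite sum $t^\beta\sum_k(\log t)^kf_k(x/t)$. Each $f_k$ is smooth on $\R\setminus\{0\}$. It expands at $0^\pm$ in integer powers of $v$, and at $\pm\infty$ in integer powers of $|x/t|$ with exponent at most $\beta$.

A \emph{neck profile of order $\alpha$} is a finite sum $t^\alpha\sum_k(\log t)^kf_k(X)$. Each $f_k$ is smooth on $\R$ and expands at $\pm\infty$ in integer powers of $u$.

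By Taylor's formula in the charts, every $f\in\A^{\alpha,\beta}$ has a unique wave profile $f^{\rm w}=t^\beta O(v^{\alpha-\beta})$ and a unique neck profile $f^{\rm n}=t^\alpha O(u^{\beta-\alpha})$ such that
\begin{equation}\label{lead}
f-(1-\theta(X))f^{\rm w}\in\A^{\alpha,\beta+1},\qquad f-\theta(x/t)f^{\rm n}\in\A^{\alpha+1,\beta}.
\end{equation}
For the same reason, the two orders of a function in these classes can be checked separately.

Expanding the successive wave profiles of $f$ at infinity gives its \emph{corner series} $\hat f$. This is a formal series in $t^j|x|^m$, $j\ge0$, with coefficients polynomial in $\log t$ and $\log|x|$. We call $j+m$ the \emph{total degree}. We say that $f$ is \emph{regular} if $\log t$ does not occur for $j=0$. Regular functions form an algebra preserved by $\d_x$. If $f\in\A^{\alpha,\beta}$ is regular, then $f_t\in\A^{\alpha-1,\beta-1}$.

\subsection{Two model problems}

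\begin{lemma}\label{schwarz}
Let $f$ be real and smooth on $\R\setminus\{0\}$, with expansions at $\pm\infty$ whose exponents are at most $b>-1$. Assume that $f$ either is smooth at $0$, or has expansions at $0^\pm$ whose exponents are at least $b_0\in(-1,0]$. Then $f=\Im h$ for a holomorphic function $h$ in the upper half-plane with the same properties. The expansions of $h$ consist of terms $z^\mu P(\log z)$, where $\mu$ is an integer or an exponent of $f$.
\end{lemma}

\begin{proof}
For large $n$ take
\[
h(z)=\frac{(1+z^2)^n}\pi\int\frac{f(x)\,dx}{(1+x^2)^n(x-z)}.
\]
The expansions of such a Cauchy integral are classical. They follow by Mellin inversion on each half-line, using $\int_0^\infty x^{s-1}(x-z)^{-1}dx=\pi(-z)^{s-1}/\sin\pi s$ and shifting the contour. By Lemma \ref{im}, the terms at infinity with $\mu>b$ form a real polynomial, which we subtract.
\end{proof}

\begin{lemma}\label{wave}
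Let $\beta\ge1$, and let $f_1=t^{\beta-1}O(v^{-1})$ and $f_3=t^{\beta-2}O(v^{2-q})$ be real wave profiles of degrees $\beta-1$ and $\beta-2$. The system
\begin{equation}\label{wsys}
\zeta_t+(x^2\chi_x)_x=f_1,\qquad \chi_t-\zeta_{xx}=f_3\qquad(x\ne0)
\end{equation}
has a solution in real regular wave profiles, of degrees $\beta$ and $\beta-1$, such that
\begin{equation}\label{wexp}
\zeta=A_0(t)+A_1(t)x+t^\beta O(v^q),\qquad \chi=t^{\beta-1}O(v^{-1}).
\end{equation}
The functions $A_0,A_1$ are the same on both sides of $x=0$.
\end{lemma}

\begin{proof}
Consider $x>0$. The other side follows by reflection. With $\Psi=\zeta+ix\chi$, the system is the Schr\"odinger equation
\begin{equation}\label{schr}
\Psi_t-ix\Psi_{xx}=f:=f_1+ixf_3=t^{\beta-1}O(v^{-1}).
\end{equation}

\step{Step 1: A particular solution.} Solve \eqref{schr} in corner series by repeated integration from $t=0$. This does not raise the degree in the logarithms, and the result is regular. After summing the series asymptotically, we may assume that $f$ decays rapidly as $\xi=x/t\to\infty$. For $\Psi=t^\beta\sum(\log t)^k\Psi_k(\xi)$ we get the triangular system
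\[
-i\xi\Psi_k''-\xi\Psi_k'+\beta\Psi_k=f_k-(k+1)\Psi_{k+1}.
\]
The homogeneous equation is $\Psi''=i\Psi'-i\beta\Psi/\xi$, whose propagator grows at most polynomially for $\xi\ge1$. Variation of constants from infinity gives a rapidly decaying solution. The point $\xi=0$ is a regular singular point with exponents $0$ and $1$. Hence $\Psi$ is a wave profile, and $\Psi=t^\beta O(v^0)$.

\step{Step 2: Homogeneous solutions.} Let $\mathrm U$ be Tricomi's confluent hypergeometric function. By Kummer's equation,
\[
Y^\mu=\Gamma(1-\mu)\,t^\mu\,\mathrm U(-\mu,0,ix/t)
\]
solves \eqref{schr} with $f=0$. It is meromorphic in $\mu$. As $t/x\to0$ it expands in the monomials $t^jx^{\mu-j}$, locally uniformly in $\mu$ away from the poles \cite[\S13.7]{DLMF}. As $x\to0$, the convergent series \cite[13.2.9, 13.2.11]{DLMF} give
\[
Y^\mu=t^\mu+\frac\pi2\mu t^{\mu-1}x-i\mu t^{\mu-1}x\Big(\log\frac xt+\varkappa(\mu)\Big)+O(x^2\log x),
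\]
where $\varkappa$ is meromorphic and real on the real axis. For $k\ge0$, the coefficient of $(\mu-\beta)^k$ in the Laurent series of $Y^\mu$ is a regular wave profile, equal to $t^\beta(\log t)^k/k!$ at $x=0$. Consequently, for every $A\in t^\beta\R[\log t]$ there is a regular homogeneous solution $Y_A$ with
\[
\Re Y_A=A+\tfrac\pi2\dot Ax+t^\beta O(v^{2q-2}),\qquad \Im Y_A=t^\beta O(v^{q-1}).
\]

\step{Step 3: Conditions at $x=0$.} We have $x(x\chi)_{xx}=f_1-\zeta_t=t^{\beta-1}O(v^{-1})$. So $x\chi=A+t^\beta O(v^{q-2})$ for some $A\in t^\beta\R[\log t]$. Subtracting $iY_A$ gives $\chi=t^{\beta-1}O(v^{-1})$.

Then $\zeta_{xx}=\chi_t-f_3=t^{\beta-2}O(v^{2-q})$. This gives \eqref{wexp} on each side, with coefficients $A_0^\pm,A_1^\pm$. Finally add $Y_{C_+}$ on the right and the reflection of $Y_{C_-}$ on the left, where
\[
C_+-C_-=A_0^--A_0^+,\qquad \tfrac\pi2(\dot C_++\dot C_-)=A_1^--A_1^+.\qedhere
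\]
\end{proof}

\subsection{The iteration}
We describe $w$ by its real restriction $\varphi$ to the axis. For a function $f$ on the axis, let $f[\eta]$ be the asymptotic sum of $\sum_k(i\eta)^k\d_x^kf/k!$. When $\eta\in\A^{2q,2}$, each term gains $(q,1)$ over the preceding one. In view of \eqref{cx}, the residual of $(\eta,\varphi,W)$ is $F=(F_1,F_2,F_3)$, where
\begin{align*}
F_1&=\eta_t+\d_x\Im\varphi[\eta],\qquad F_2=\d_x\Im(W-\varphi)[\eta],\\
F_3&=\Re(\varphi_t-\rho W_t)[\eta]+\tfrac12\big|\varphi_x[\eta]\big|^2-\tfrac\rho2\big|W'[\eta]\big|^2+g\eta-\H(\eta).
\end{align*}
The function $W$ will always be holomorphic for $y>0$. Let $\lambda_{jm}\in\R[\log t]$ be the free coefficient of $t^jz^m$ in $\hat W$. The coefficients with $m\ge1$ describe the ambient flow that comes from the rest of the jet. Those with $m\le-1$ are multipoles emitted by the neck.

A triple of regular functions is \emph{admissible} if
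\[
\eta-r^2\in\A^{2q+1,3},\qquad \varphi_x\in\A^{q-1,1},\qquad \varphi,\ W,\ W'-\lambda_{01}\in\A^{1,1},\qquad W''\in\A^{0,0}.
\]
A regular triple $(\zeta,\chi,\omega)$ is an \emph{increment of level $\beta$} if
\[
\zeta,\omega\in\A^{\beta,\beta},\qquad \zeta_x\in\A^{\beta-1,\beta-1},\qquad \chi,\omega'\in\A^{\beta-2,\beta-1}.
\]
We also set
\begin{gather*}
\mathcal R_\beta=\A^{\beta-2,\beta-1}\times\A^{\beta-2,\beta-1}\times\A^{\beta-q,\beta-2},\\
\mathcal L(\zeta,\chi,\omega)=\big(\zeta_t+(r^2\chi_x)_x,\ \ \Im\omega'+\lambda_{01}\zeta_x-(r^2\chi_x)_x,\ \ \chi_t-\zeta_{xx}\big).
\end{gather*}

\begin{lemma}\label{pert}
Adding an increment of level $\beta\ge2q+1$ to an admissible triple gives an admissible triple. It changes $F$ by $\mathcal L(\zeta,\chi,\omega)$ modulo $\mathcal R_{\beta+1}$.
\end{lemma}

\begin{proof}
Admissibility follows from the definitions. The leading parts of the change in $\Im\varphi[\eta]$, other than $r^2\chi_x$, are $(\eta-r^2)\chi_x$ and $\zeta(\varphi+\chi)_x$. Those of the change in $W[\eta]$, other than $\omega+i\lambda_{01}\zeta$, are $i(\eta+\zeta)\omega'$ and $i\zeta(W'-\lambda_{01})$. The $x$-derivatives of these four expressions have order $(\beta-1,\beta)$.

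The leading errors in $F_3$, and their orders, are
\[
\begin{array}{c|c|c|c}
\varphi_x\chi_x,\ \chi_x^2&W'\overline{\omega'},\ |\omega'|^2&\omega_t,\ \zeta W_t',\ \zeta W''\overline{W'},\ g\zeta&\d_x\big(\A^{2q,2}\cdot\zeta_x\big)\\ \hline
(\beta-3,\beta-1)&(\beta-2,\beta-1)&(\beta-1,\beta-1)&(\beta+q-1,\beta)
\end{array}
\]
The last column comes from $\H$. Since $q\ge4$, all of them have order $(\beta+1-q,\beta-1)$. The remaining terms carry further factors $\eta\d_x$ or $\zeta\d_x$, and the same count applies to them.
\end{proof}

Fix integers $L_j\ge0$, with $L_j=0$ for $j\le2q$. A \emph{parameter} is a family $\lambda=(\lambda_{jm})_{j\ge0,\,m\ge1}$ with $\deg\lambda_{jm}\le L_j$. We write $\lambda_n$ and $\lambda_{<n}$ for the finitely many entries with $j+m=n$ and $j+m<n$.

\begin{proposition}\label{local}
For every parameter $\lambda$ there are an admissible triple $(\eta,\varphi,W)$ and polynomials $(\eta^b,\varphi^b,W^b)$ with the following properties.
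\begin{enumerate}
\item[(a)] $F_1$, $F_3$ and $\Im(W-\varphi)[\eta]$ are $O(t^\infty)$.
\item[(b)] The free coefficients of $\hat W$ are the given $\lambda_{jm}$ for $m\ge1$. They vanish for $m=0$, and for $m<0$ when $j+m<2q$.
\item[(c)] The part of $\hat\eta$ of total degree $\beta$, and the parts of $\hat\varphi$ and $\hat W$ of total degree $\beta-1$, are polynomial functions of $\lambda_{<\beta}$.
\item[(d)] $\varphi_x+\dot ax/r^2\in\A^{q,1}$, \ $(\eta-\eta^b)_{xx}\in\A^{2q-2,2q-2}$, \ and $W'[\eta]-(W^b)'[\eta^b]\in\A^{2q-1,2q-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
At each level $\beta$ the function $\omega$ is determined only up to real combinations of $t^j(\log t)^kz^m$, with $m\ge0$ and $j+m=\beta$. We always choose this combination so that (b) holds in total degree $\beta$ for $m\ge0$.

\step{Step 1: A pinched background.} Begin with
\[
\eta=x^2,\qquad \varphi=\big(2+\tfrac\rho2\lambda_{01}^2\big)t,\qquad W=\lambda_{01}(z-iz^2)+\lambda_{02}z^2+\lambda_{11}tz.
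\]
Then $F$ vanishes at the origin to orders $2,2,1$. For $\beta=3,\dots,2q$ we add homogeneous polynomials $\zeta,\chi,\omega$ of degrees $\beta,\beta-1,\beta$. They must solve \eqref{wsys} and
\begin{equation}\label{om}
\Im\omega'=(x^2\chi_x)_x-\lambda_{01}\zeta_x+f_2,
\end{equation}
where $-(f_1,f_2,f_3)$ is the part of $F$ of degrees $\beta-1,\beta-1,\beta-2$. All other changes in $F$ have higher degree.

Assume inductively that $x^2$ divides $\eta$ and that $x$ divides $\varphi_x$. Then $x^2$ divides $f_1$. The coefficients of $x^k$ in \eqref{wsys} are
\[
\dot\zeta_k+k(k+1)\chi_k=f_{1k},\qquad \dot\chi_k-(k+1)(k+2)\zeta_{k+2}=f_{3k}.
\]
We solve these successively with $\zeta_0=\zeta_1=\chi_0=\chi_1=0$, which preserves the divisibility. Equation \eqref{om} has a polynomial solution. The outcome is $(\eta^b,\varphi^b,W^b)$, and its residual lies in $\mathcal R_{2q+1}$.

\step{Step 2: Opening the neck.} Let $P_0=1$ and $P_1=x\log x$. For $j\ge2$ define $P_j=x^j(c_j\log x+d_j)$ by $xP_j''=P_{j-1}$. Then
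\[
\zeta+ix\chi=\sum_{j=0}^{2q}(-i)^ja^{(j)}(t)P_j(x)
\]
solves \eqref{schr} with $f=0$. Extend $\zeta$ and $\chi$ evenly. They satisfy
\[
\zeta=a+t^{2q}O(v^{2q-2}),\qquad \chi=-\dot a\log|x|+t^{2q-1}O(v^{2q-2}).
\]
Solve \eqref{om} with $f_2=0$ by Lemma \ref{schwarz}, and integrate from $z=0$. Then $\omega'=t^{2q-1}O(v^0)$. The function $\omega$ is regular. Indeed, by Lemma \ref{im} a factor $\log t$ at $j=0$ can occur only in the free coefficient, and $L_0=0$.

We regularize wave profiles in the neck by setting
\begin{equation}\label{reg}
\begin{gathered}
\zeta^*=A_0+A_1x+(1-\theta(X))(\zeta-A_0-A_1x),\\
\chi^*=(1-\theta(X))\chi,\qquad \omega^*=\omega(t,z+i\ell).
\end{gathered}
\end{equation}
Here $A_0=a$ and $A_1=0$. Thus $\zeta^*-a\in\A^{4q-2,2q}$, $\omega^*\in\A^{2q,2q}$, and $\chi^*,(\omega^*)'\in\A^{2q-1,2q-1}$. Adding \eqref{reg} to the background gives an admissible triple.

Its residual lies in $\mathcal R_{2q+1}$. The wave orders follow from the count in Lemma \ref{pert} with $\beta=2q$, because the leading wave profile of $\mathcal L(\zeta^*,\chi^*,\omega^*)$ is zero. In the neck, $\Im\varphi[\eta]$ has order $3q-1$, so the changes in $F_1$ and $F_2$ have order $2q-1$. The change in $F_3$ has neck order $2q-2\ge q+1$.

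\step{Step 3: Correction in the wave zone.} Suppose that $F\in\mathcal R_\beta$ with $\beta\ge2q+1$, and let $-(f_1,f_2,f_3)$ be its wave profile. Then $f_1,f_2=t^{\beta-1}O(v^{-1})$ and $f_3=t^{\beta-2}O(v^{2-q})$, and $f_2$ is regular.

Solve \eqref{wsys} by Lemma \ref{wave}. Solve \eqref{om} as in Step 2, now with $\omega'=t^{\beta-1}O(v^{-1})$. By \eqref{wexp}, the triple \eqref{reg} is an increment of level $\beta$. Its image under $\mathcal L$ lies in $\mathcal R_\beta$ and has wave profile $(f_1,f_2,f_3)$. After adding it, Lemma \ref{pert} and \eqref{lead} give
\[
F\in\A^{\beta-2,\beta}\times\A^{\beta-2,\beta}\times\A^{\beta-q,\beta-1}.
\]

\step{Step 4: Correction in the neck.} Let $-(g_1,g_2,g_3)$ be the neck profile of this residual. Then $g_1,g_2=t^{\beta-2}O(u^2)$ and $g_3=t^{\beta-q}O(u^{q-1})$. We solve, in neck profiles,
\[
(r^2\chi_x)_x=g_1,\qquad \Im\omega'=g_1+g_2,\qquad -\zeta_{xx}=g_3.
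\]
Note that $u^2=|X|^{-2/(q-1)}$ with $0<2/(q-1)<1$.

The first equation gives $\chi_X=(1+X^2)^{-1}\big(C(t)+\int_0^Xg_1\,dX'\big)$. We choose $C(t)$ and the constant of integration so that $\chi\to0$ at both ends. Then $\chi=t^{\beta-2}O(u^2)$. Lemma \ref{schwarz} and integration from $0$ give $\omega=t^{\beta+q-2}O(u^{3-q})$ and $\zeta=t^{\beta+q}O(u^{1-q})$.

Multiply $\zeta$ and $\chi$ by $\theta(x/t)$, and multiply $\omega$ by $\exp\big(1-\sqrt{1-iz/t}\,\big)$. The resulting functions have orders $(\beta+q,\beta+1)$, $(\beta-2,\beta)$ and $(\beta+q-2,\beta+1)$, and their corner series vanish. They form an increment of level $\beta$. Its image under $\mathcal L$ has wave orders $\beta,\beta,\beta-1$ and neck profile $(g_1,g_2,g_3)$. The term $\chi_t$ does not contribute to this profile, because $\beta-3>\beta-q$. After adding the increment, $F\in\mathcal R_{\beta+1}$.

\step{Step 5: Conclusion.} Sum all the increments asymptotically. By Lemma \ref{pert}, $F=O(t^\infty)$. Hence $\Im(W-\varphi)[\eta]$ equals its value $C(t)\in\A^{2q,2q}$ at $x=0$, modulo $O(t^\infty)$. Subtracting $iC(t)$ from $W$ gives (a). Property (b) holds by construction, since $\hat W$ is a polynomial below total degree $2q$.

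All the model problems are linear, so we may solve them by linear maps chosen once and for all. Modulo any fixed order, $F$ is a polynomial in the unknowns and their derivatives. By induction, each increment of level $\beta$ is a polynomial in $\lambda_{<\beta+1}$. The profiles $\zeta,\chi$ of Steps 1--3 are computed before $\lambda_\beta$ is used. This proves (c).

For (d), the function $\varphi-\varphi^b+\dot a\log r$ lies in $\A^{2q-1,2q}+\A^{4q-3,2q-1}$. So its neck profile $k$ of order $2q-1$ tends to $0$ as $X\to\pm\infty$. The neck profile of the equation $F_1=O(t^\infty)$ is $(r^2k_x)_x=0$. Hence $k=0$, which gives the first claim.

We also have $\eta-\eta^b,\,W-W^b\in\A^{2q,2q}$ and $\varphi-\varphi^b,\,(W-W^b)'\in\A^{2q-1,2q-1}$. This gives the third claim. Subtracting the two expressions for $F_3$, we obtain $\H(\eta)-\H(\eta^b)\in\A^{2q-2,2q-2}$, which gives the second.
\end{proof}

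\section{Matching with the ambient flow}\label{s:match}

In this section we choose $\lambda$ so that it is the flow actually induced by the rest of the jet. The main result is Proposition \ref{approx}.

\subsection{The outer expansion}
We seek formal solutions of \eqref{cx} of the form
\[
\eta=\sum_{j\ge0}t^j\eta_j,\qquad w=\sum_{j\ge0}t^jw_j,\qquad W=\sum_{j\ge0}t^jW_j,
\]
where the coefficients with $j\ge1$ are polynomials in $\log t$. The functions $w_j,W_j$ are holomorphic in $\Omega_0^-,\Omega_0^+$. They are evaluated at $Z$ by Taylor's formula about $Z_0=x+i\eta_0$. They are periodic, apart from the terms $U^-z$ in $w_0$ and $U^+z$ in $W_0$.

We prescribe $\eta_0$, the trace $\psi_0=\Re(w_0-\rho W_0)|_{\Gamma_0}$, and the free coefficients $\lambda_{jm}$ of $W_j$ for $1-j\le m\le-1$. Those with $m=0$ are set to zero.

\begin{lemma}\label{outer}
Let $N\ge0$, let $\eta_0$ be as in Proposition \ref{static}, and let $\psi_0\in X_N^1$ apart from its period. These data determine, uniquely and continuously, the coefficients
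\[
\eta_j\in X_N^{2-j},\qquad w_j\in X_N^{1-j},\qquad W_j\in X_{N+1}^{1-j}\qquad(0\le j\le N).
\]
Their degree in $\log t$ is bounded in terms of $j$ and of the degrees of the prescribed $\lambda_{j'm}$ with $j'\le j$. It is zero if those coefficients vanish.
\end{lemma}

\begin{proof}
For $j=0$ subtract $U^\pm z$ and apply Proposition \ref{static} with $d=1$. Let $j\ge1$. The map $\d_t:t^j\R[\log t]\to t^{j-1}\R[\log t]$ is bijective. Traces of derivatives are obtained by applying $(1+i\eta_0')^{-1}\d_x$ to traces. Counting $t$ as having degree one, $\eta-\eta_0$ has degree $2$, while $w$ and $W$ have degree $1$. So each successive term in Taylor's formula gains one degree.

The first equation of \eqref{cx} at order $t^{j-1}$ gives $\eta_j$. It lies in $X_N^{2-j}$ because $\Im w_{j-1}|_{\Gamma_0}\in X_N^{3-j}$.

The second equation at order $t^j$ and the third at order $t^{j-1}$ give \eqref{tr} for $(w_j,W_j)$. The data are $h_1\in X_N^{2-j}$ and $h_2\in X_N^{1-j}$. They are polynomials in functions already found and in their derivatives, with coefficients that are smooth functions of $\eta_0'$. We apply Proposition \ref{static} with $d=1-j$ to each power of $\log t$.
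\end{proof}

\subsection{The fixed point}
By Proposition \ref{local}(c), the multipoles $\lambda_{j'm}$ with $m<0$ and $j'\le j$ are polynomials in $\lambda_{<j}$. Their degree in $\log t$ is therefore bounded in terms of $L_0,\dots,L_{j-2}$. We define $L_j$ recursively as the resulting bound in Lemma \ref{outer}. By Proposition \ref{local}(b), $L_j=0$ for $j\le2q$, as required.

\begin{proposition}\label{fixed}
There are a parameter $\lambda$ and data $(\eta_0,\psi_0)$, equal to $(\eta_*,\psi_*)$ for $\delta\le|x|\le\pi$, with the following property. The outer expansion exists to all orders, and its expansion at $z=0$ is the corner series of the solution in Proposition \ref{local}.
\end{proposition}

\begin{proof}
Set $t=0$ in the corner series of $\big(\eta,\Re(\varphi-\rho W)[\eta]\big)$. The result is $(x^2,0)+\sum_{\beta\ge2}e_\beta$. Here $e_\beta$ is a pair of terms of degrees $\beta$ and $\beta-1$, and the first component of $e_2$ is zero. By Proposition \ref{local}(c), $e_\beta$ is a polynomial in $\lambda_{<\beta}$. We put
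\begin{equation}\label{data}
(\eta_0,\psi_0)=(\eta_*,\psi_*)+\sum_{\beta\ge2}\theta(x/\epsilon_\beta)\,e_\beta(\lambda_{<\beta}),
\end{equation}
with $\epsilon_\beta<\delta/2$ to be chosen, and we prescribe the multipoles of the local solution. Let $\lambda'_{jm}$, for $m\ge1$, be the free coefficients of the resulting $W_j$. We want $\lambda'=\lambda$.

Let $E_n=S^{\max(n+1,3)}\times S^n$. Apply Lemma \ref{outer} with $N=n-1$. It shows that $\lambda'_n$ is a continuous function of $\lambda_{<n}$ and of the tail $\sum_{\beta>n}$ of \eqref{data}, regarded as an element of $E_n$ near $0$. For $\beta>n$ we have $\theta(x/\epsilon)e_\beta\to0$ in $E_n$ as $\epsilon\to0$, uniformly for bounded $\lambda_{<\beta}$.

We now choose inductively $\epsilon_n$, a closed ball $\mathcal K_n$ in the finite-dimensional space of the $\lambda_n$, and a closed convex neighbourhood $\mathcal V_n$ of $0$ in $E_n$. Suppose this has been done for indices below $n$, and restrict $\lambda_{<n}$ to $\prod_{k<n}\mathcal K_k$. If $n\ge2$, take $\epsilon_n$ so small that $\theta(x/\epsilon_n)e_n$ has these properties:
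\begin{itemize}
\item it lies in $2^{-n}\mathcal V_k$ for each $k<n$;
\item its first $n$ seminorms in each $E_k$, $k<n$, are at most $2^{-n}$;
\item its first component is bounded in modulus by $2^{-n}\eta_*$.
\end{itemize}
By continuity and compactness there is a neighbourhood $\mathcal V_n$ such that $\lambda_n'$ is bounded when the tail lies in $\mathcal V_n$. Let $\mathcal K_n$ contain all these values.

For $\lambda\in\mathcal K=\prod_n\mathcal K_n$, the $n$-th tail converges in $E_n$, uniformly in $\lambda$, to an element of $\mathcal V_n$. Moreover $\eta_0\ge\eta_*/2$. So $\lambda\mapsto\lambda'$ maps the compact convex set $\mathcal K$ to itself, and it is continuous for the product topology. By the Schauder--Tychonoff theorem it has a fixed point.

At the fixed point, the two formal series solve \eqref{cx} with the same data and the same free coefficients. They coincide, by induction on $j$ and Remark \ref{formal}.
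\end{proof}

\subsection{The global approximate solution}
For $|x|\le\pi$ we write $f=\O(h)$ if $|(t\d_t)^i(r\d_x)^jf|\le C_{ij\epsilon}R^{-\epsilon}h$ for all $i,j\ge0$ and $\epsilon>0$.

\begin{proposition}\label{approx}
There are $t_0\le1/2$ and a smooth $\u^a=(\eta,\psi)$ on $(0,t_0]$ such that $\d_t\u^a-\X(\u^a)=O(t^\infty)$. Every derivative of $\u^a$ is bounded by a power of $1/t$. As $t\to0$, $\u^a\to(\eta_0,\psi_0)$ in $C^\infty_{\rm loc}(\T\setminus\{0\})$. For some polynomials $\Pi_1,\Pi_2$ in $(t,x)$,
\begin{gather}
\eta=r^2+\O(r^2R),\qquad \eta_t=\dot a+\O(r^2),\qquad V^-=-\dot ax/r^2+\O(r),\label{b1}\\
\eta_{xx}=\Pi_1+\O(R^{2q-2}),\qquad \eta_{txx}=\d_t\Pi_1+\O(R^{2q-3}),\label{b2}\\
V^+-iB^+=\Pi_2+\O(R^{2q-1}).\label{b3}
\end{gather}
\end{proposition}

\begin{proof}
For $|z|<3t^{1/2}$ take the local solution. As inner potential take an asymptotic sum of $\sum(iy)^k\d_x^k\varphi/k!$ for $0\le y\le2r^2$. It is real on the axis, and its $\bar\d$ is $O(t^\infty)$.

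For $|z|>t^{1/2}/2$, the $j$-th term of the outer expansion is $O(t^{j/2})$, and each derivative costs a fixed power of $t$. So this expansion can be summed asymptotically, and $|\eta-\eta_0|\le t^{1/3}\eta_0$ there.

Before summing, extend $w_j$ and $W_j$ smoothly across $\Gamma_0$ by Seeley's reflection in the variable $y'=y/\eta_0$. Then $\bar\d w_j$ and $\bar\d W_j$ vanish to infinite order at $y'=1$, and derivatives in $y'$ cost no powers of $1/|x|$. By Taylor's formula, the sums satisfy \eqref{cx} and the Cauchy--Riemann equations in $\Omega^\pm$ up to $O(t^\infty)$.

On the overlap, both constructions are asymptotic to the same corner series, by Proposition \ref{fixed}. They therefore differ by $O(t^\infty)$. We join them with the cutoff $\theta(|z|/t^{1/2})$, using $|x|$ in place of $|z|$ for $\eta$. We then put $\psi=\Re(w-\rho W)|_\Gamma$.

By Lemma \ref{poly}(b), the exact velocity traces of $(\eta,\psi)$ differ from the approximate ones by $O(t^\infty)$. For the time derivatives, interpolate with the bounds of Lemma \ref{poly}(a). This proves $\d_t\u^a-\X(\u^a)=O(t^\infty)$.

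In the local region, \eqref{b1}--\eqref{b3} follow from admissibility and Proposition \ref{local}(d). They pass to the outer region, because an outer expansion whose corner series has total degree at least $n$ is $\O(|x|^n)$ there. For $\eta_t$ we use that $\eta_1$ contains no $\log t$.
\end{proof}

\begin{corollary}\label{coef}
Put $h^-=\eta$ and $h^+=1$. For small $t_0$, the coefficients associated with $\u^a$ satisfy
\begin{gather*}
C^{-1}r^2\le\eta\le Cr^2,\qquad t|\eta_t|\le C\eta,\qquad \|\eta\|_{W^{2,\infty}}+\|\eta_t\|_{W^{1,\infty}}+\|B^\pm\|_{W^{1,\infty}}\le C,\\
\|V_x^\pm\|_{L^\infty}+\|\mathfrak a\|_{H^1}\le C/t,\\
\|f\|_{L^\infty}+\|f/\sqrt{h^\pm}\|_{L^2}+\|\sqrt{h^\pm}\,f_x\|_{L^2}\le C\qquad\text{for }f=V^\pm\text{ and }f=tV_t^\pm.
\end{gather*}
\end{corollary}

\begin{proof}
We have $B^-=\eta_t+V^-\eta_x=\O(\dot a+r^2)$. Since $R^q\le Cr$,
\[
\dot a/r^2\le CR^{2q-1}/r^2\le C|x|^{-1/q}.
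\]
Moreover $\dot a/r^2\le2q/t$, and $|x|^{-1/q-\epsilon}\in L^2$. The claims now follow from \eqref{b1}--\eqref{b3}.
\end{proof}

\section{A priori estimates}\label{s:est}

The main result of this section is Proposition \ref{apriori}. We use the norms
\[
\|(\eta,\psi)\|_s=\|\eta\|_{H^{s+1/2}}+\|\psi_x\|_{H^{s-1}}.
\]

\subsection{The linearized energy}
The usual estimate for \eqref{lin} involves $V^-_{xx}$, which is too large in the neck. We use instead the Hamiltonian of \eqref{lin}, including its indefinite transport term.

\begin{lemma}\label{energy}
Let $(\zeta,\dot\psi)$ be a smooth solution of $\d_t(\zeta,\dot\psi)=d\X(\u^a)(\zeta,\dot\psi)+f$. There is a quadratic form $E$ in $(\zeta,\dot\psi)$, depending on $t$, such that
\[
\|(\zeta,\dot\psi)\|_0\le Ct^{-q}E^{1/2},\qquad \frac{dE}{dt}\le\frac CtE+CE^{1/2}\|f\|_1 .
\]
\end{lemma}

\begin{proof}
Let $Q=\langle G^-\Phi^-,\Phi^-\rangle+\rho\langle G^+\Phi^+,\Phi^+\rangle$. In the flattened variables, $\langle G^\pm\Phi^\pm,\Phi^\pm\rangle$ is the minimum, over all extensions $\tilde\Phi$ of $\Phi^\pm$, of
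\[
\iint h^\pm\Big(\tilde\Phi_x-\frac{k^\pm\eta_x}{h^\pm}\tilde\Phi_{y'}\Big)^2+\frac{\tilde\Phi_{y'}^2}{h^\pm},\qquad k^-=y',\quad k^+=1.
\]
This form is comparable to $\iint h^\pm\tilde\Phi_x^2+\tilde\Phi_{y'}^2/h^\pm$. By Corollary \ref{coef}, its time derivative is at most $C/t$ times itself. Hence $|\d_tQ|\le CQ/t$ at fixed $\Phi^\pm$.

Let $\bar\Phi$ be the average of the minimizer over the layer of $y'$-width $\tau\le1$ next to $\Gamma$. Then $\|\sqrt{h^\pm}\,\bar\Phi_x\|_{L^2}^2\le CQ/\tau$ and $\|(\Phi^\pm-\bar\Phi)/\sqrt{h^\pm}\|_{L^2}^2\le C\tau Q$. Consequently, for $k\in H^1$,
\begin{equation}\label{trace}
|\langle k,\Phi_x^\pm\rangle|\le CQ^{1/2}\big(\tau^{-1/2}\|k/\sqrt{h^\pm}\|_{L^2}+\tau^{1/2}\|\sqrt{h^\pm}\,k_x\|_{L^2}\big).
\end{equation}
For $k=V^\pm\zeta$ or $k=tV_t^\pm\zeta$, Corollary \ref{coef} bounds the right-hand side by
\begin{equation}\label{cross}
CQ^{1/2}\big(\tau^{-1/2}\|\zeta\|_{L^\infty}+\tau^{1/2}\|\zeta_x\|_{L^2}\big).
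\end{equation}
Define
\[
H=\tfrac12Q+\int\zeta\jump{V\Phi_x}+\tfrac12\int c\zeta_x^2,\qquad E=H+M\|\zeta\|_{L^2}^2 .
\]
Choose $\tau$ small and use $\|\zeta\|_{L^\infty}^2\le C\|\zeta\|_{L^2}\|\zeta\|_{H^1}$. For a large constant $M$ we find that $E$ is comparable to $Q+\|\zeta\|_{H^1}^2$, uniformly in $t$. The first inequality follows from this and \eqref{trace}.

By \eqref{shape}, the gradients of $H$ in $\Phi^-$, $\Phi^+$ and $\zeta$ are $\mathcal N$, $-\rho\mathcal N$ and $\mathcal P$. So \eqref{lin} gives
\[
\frac{dH}{dt}=\tfrac12\d_tQ+\int\zeta\jump{V_t\Phi_x}+\tfrac12\int c_t\zeta_x^2+\big\langle\mathcal N,\ f_2-\jump Bf_1-\mathfrak a\zeta\big\rangle+\langle\mathcal P,f_1\rangle .
\]
The first three terms are bounded by $CE/t$, using \eqref{cross}.

Extending $k$ independently of $y$ shows that $\langle G^-k,k\rangle\le\int\eta k_x^2$. Together with \eqref{cross}, this yields
\[
|\langle\mathcal N,k\rangle|\le CE^{1/2}\|k_x\|_{L^2},\qquad |\langle\mathcal P,k\rangle|\le CE^{1/2}\|k\|_{H^1}.
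\]
These bounds control the last two terms, and also $\frac d{dt}\|\zeta\|_{L^2}^2=2\langle\zeta,\mathcal N+f_1\rangle$.
\end{proof}

\subsection{Paralinearization with polynomial bounds}
The paralinearization of the DN operator is due to Alazard and M\'etivier \cite{AM}. We need constants that are polynomial in the inverse thickness, so we give a direct proof. The notation is recalled in Appendix \ref{app}.

Let $D=-i\d_x$, and let $P_+$ be the projection onto positive frequencies. It acts on the periodic parts of $\psi$ and $\psi^\pm$. With coefficients computed from $\u$, put
\begin{gather*}
\mathbf M(\zeta,\dot\psi)=P_+\big(\zeta,\ \dot\psi-T_{\jump B}\zeta\big),\qquad
\mathbf L=\begin{pmatrix}-\d_xT_V&D/(1+\rho)\\ -DT_cD+T_eD&-T_V\d_x\end{pmatrix},\\
V=\frac{V^-+\rho V^+}{1+\rho},\qquad e=\frac{\rho\,(V^--V^+)^2}{1+\rho}.
\end{gather*}

\begin{lemma}\label{para}
Let $s\ge20$ and $\Lambda\ge2$. Assume $\eta\ge\Lambda^{-1}$, $\|\u\|_s\le\Lambda$ and $\|\eta\|_{W^{1,\infty}}\le C_0$. Then $\|\mathbf M\X(\u)-\mathbf L\mathbf M\u\|_{s+1/2}\le C\Lambda^C$.
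\end{lemma}

\begin{proof}
In this proof, membership of a space always includes a bound $C\Lambda^C$. Let $f_j=w^{(j)}|_\Gamma$, so that $\d_xf_j=(1+i\eta_x)f_{j+1}$. By Lemma \ref{poly}, $f_1,\dots,f_6\in W^{2,\infty}$.

Apply Cauchy's formula, with kernel $\frac12\cot\frac{z'-z}2$, to $w^{(5)}$ in $\Omega^-$, and let $z\to Z(x)$. By Plemelj's formula, $P_+f_5$ equals the sum of a constant, an integral over the axis, and
\[
-\frac1{2\pi i}\int f_5(x')\,\d_{x'}\log\frac{\sin\frac12(Z(x')-Z(x))}{\sin\frac12(x'-x)}\,dx' .
\]
The axis is at distance at least $\Lambda^{-1}$ from $\Gamma$, and $|w^{(5)}|\le\|f_5\|_{L^\infty}$ on it. Since $\eta\in C^{s-1/4}$, both kernels lie in $C^{s-9/4}$. Thus $P_+f_5\in H^{s-3}$.

Set $g_j=P_+(f_j-iT_{f_{j+1}}\eta)$. Paralinearizing the product $\eta_xf_{j+1}$ gives
\[
\d_xg_j-(1+iT_{\eta_x})g_{j+1}\in H^{s+1},\qquad 0\le j\le4.
\]
Starting from $g_5\in H^{s-3}$, we gain one derivative at each step and reach $g_0\in H^{s+2}$. The same argument applies to $W$, with negative frequencies.

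Write $\Sigma=\Theta|_\Gamma$, $\Phi^\pm=\psi^\pm-T_{B^\pm}\eta$ and $\Phi=\Phi^--\rho\Phi^+$. Since $w',W'$ have traces $V^\mp-iB^\mp$, we have shown that $\Phi^\pm=\pm i(\Sigma-T_{V^\pm}\eta)$, on positive frequencies and modulo $H^{s+2}$. In the same sense,
\[
\Sigma=T_V\eta+\frac{i\Phi}{1+\rho},\qquad \Phi^\pm=\mp\Big(\frac\Phi{1+\rho}+iT_{V^\pm-V}\eta\Big).
\]
As $G[\eta]\psi=-\Sigma_x$, this proves the first row.

For the second row we work modulo $H^{s+1/2}$. We apply Bony's formula to $\H$ and $\mathcal Q^\pm$. For $\mathcal Q^\pm$ we first rescale $(\psi_x^\pm,G[\eta]\psi)$ to unit size, using homogeneity. This gives
\[
\H(\eta)=-DT_cD\eta,\qquad \mathcal Q^\pm+T_{B^\pm}G[\eta]\psi=T_{V^\pm}\d_x\Phi^\pm .
\]
Finally, the formula for $\Phi^\pm$ gives $T_{V^-}\d_x\Phi^--\rho T_{V^+}\d_x\Phi^+=T_V\d_x\Phi-T_eD\eta$.
\end{proof}

\subsection{Uniform estimates for the regularized system}
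For $0<t_1<t_0$ put $\nu=e^{-1/t_1}$, and consider
\begin{equation}\label{visc}
\d_t\u=\X(\u)-\nu\,\d_x^4\tu,\qquad \tu=\u-\u^a,\qquad \tu(t_1)=0.
\end{equation}
Below, a norm is $O(t^\infty)$ if it is at most $C_nt^n$ for every $n$, with $C_n$ independent of $t_1$ and of the final time. In particular, $\nu=O(t^\infty)$ for $t\ge t_1$.

\begin{proposition}\label{apriori}
There is a constant $K$ with the following property. If $\u$ is a smooth solution of \eqref{visc} on $[t_1,t_2]\subset(0,t_0]$ and $\|\tu\|_{20}\le t^K$ there, then $\|\tu\|_s=O(t^\infty)$ for every $s$.
\end{proposition}

\begin{proof}
Take $K$ large. By Lemma \ref{poly} and Corollary \ref{coef}, the coefficients computed from $\u$ satisfy
\begin{equation}\label{top}
\eta\ge t^{2q}/C,\qquad \|(\eta,\eta_x,c_x,c_t,V,B^\pm)\|_{L^\infty}\le C,\qquad \|V_x\|_{L^\infty}\le C/t .
\end{equation}
The functions $V^\pm,B^\pm,c$ and their first time derivatives are bounded in $W^{3,\infty}$ by $t^{-C}$.

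\step{Step 1: The low norm.} The difference $\tu$ solves the equation linearized at $\u^a$, with a source $f$. By Taylor's formula, Lemma \ref{poly} and interpolation,
\[
\|f\|_1\le t^{-C}\|\tu\|_5^2+O(t^\infty)\le t^{K-C'}\|\tu\|_0+O(t^\infty).
\]
For $K\ge C'+q$, Lemma \ref{energy} gives $\dot E\le CE/t+O(t^\infty)$. We use the following elementary fact:
\begin{equation}\label{gron}
\dot E\le CE/t+C_nt^n,\quad E(t_1)=0,\quad n>C\qquad\Longrightarrow\qquad E(t)\le C_nt^{n+1}.
\end{equation}
It follows that $\|\tu\|_0=O(t^\infty)$.

\step{Step 2: Gain of regularity.} Suppose that $\|\tu\|_s$ is uniformly bounded for some $s\ge20$. We show that $\|\tu\|_\sigma=O(t^\infty)$ for $\sigma=s+\frac18$, which proves the proposition by induction. By interpolation, $\|\tu\|_{s-1/4}=O(t^\infty)$.

Let $\v=\mathbf M\tu$. All derivatives of $\u^a$ are polynomially bounded, so Lemma \ref{para} gives
\[
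\d_t\v=\mathbf L\v-\nu\mathbf M\d_x^4\tu+f,\qquad \|f\|_{s+1/2}\le t^{-C}.
\]
Put $\zeta=D^{-1/2}v_1$ and $\Phi=D^{1/2}v_2$. Let
\[
A=D^{1/2}(DT_cD-T_eD)D^{1/2},\qquad b=(c|\xi|^3)^{(2\sigma-1)/6},
\]
and define
\[
\mathcal E=\Re\langle AT_b\zeta,T_b\zeta\rangle+\frac1{1+\rho}\|T_b\Phi\|_{L^2}^2 .
\]
The function $c$ is bounded above and below. The symbolic calculus therefore gives
\[
\|\v\|_\sigma^2\le C\mathcal E+t^{-C}\|\v\|_{\sigma-1/2}^2=C\mathcal E+O(t^\infty).
\]
There are four contributions to $\dot{\mathcal E}$.

\emph{The off-diagonal entries of $\mathbf L$} contribute
\[
\frac1{1+\rho}\Re\big\langle\big((A^*-A)T_b+2[A,T_b]\big)\zeta,\ T_b\Phi\big\rangle.
\]
The operator $A^*-A$ has order $1$. The Poisson bracket of $b$ and $c|\xi|^3$ vanishes, so $[A,T_b]$ has order $\sigma+\frac12$. The contribution is thus at most $t^{-C}\|\v\|_s\|\v\|_{s-1/4}=O(t^\infty)$.

\emph{The diagonal entries and the time derivatives of $A$ and $b$} contribute quadratic forms of the same order as $\mathcal E$, because $V$ is real. Their principal symbols are bounded by those of $\mathcal E$ times $C(|V_x|+|Vc_x|+|c_t|)$. By \eqref{top}, they contribute at most $(C/t)\|\v\|_\sigma^2+t^{-C}\|\v\|_{\sigma-1/2}^2$.

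\emph{The source} contributes at most $t^{-C}\|f\|_{s+1/2}\|\v\|_{s-1/4}=O(t^\infty)$.

\emph{The regularization} is treated by commuting $\d_x$ with $\mathbf M$, $A$ and $T_b$. By interpolation it contributes at most
\[
-\frac\nu C\|\v\|_{\sigma+2}^2+\nu t^{-C}\|\v\|_{\sigma+3/2}^2\le\nu t^{-C'}\|\v\|_s^2=O(t^\infty).
\]

Altogether $\dot{\mathcal E}\le C\mathcal E/t+O(t^\infty)$, and \eqref{gron} gives $\|\v\|_\sigma=O(t^\infty)$. Since $\tu$ is real and $\jump B$ is bounded, $\|\tu\|_\sigma\le C(\|\v\|_\sigma+\|\tu\|_0)$.
\end{proof}

\section{Cauchy problem}\label{s:cauchy}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{poly}, $\X$ is a smooth map that loses at most three derivatives. So \eqref{visc} is a semilinear parabolic equation. It has a smooth solution, which continues as long as $\|\tu\|_{20}$ is bounded and $\eta$ is bounded below.

While $\|\tu\|_{20}\le t^K$, Proposition \ref{apriori} gives $\|\tu\|_{20}\le C_*t^{K+1}$, with $C_*$ independent of $t_1$. Choose $T\le t_0$ with $C_*T\le\frac12$. By continuity, for every $t_1<T$ the solution exists on $[t_1,T]$, and
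\[
\|\tu(t)\|_s\le C_{s,n}t^n\qquad\text{for all }s\text{ and }n.
\]
The equation gives the same bounds for the time derivatives. Let $t_1\to0$, so that $\nu\to0$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a smooth solution $\u$ of \eqref{zak} on $(0,T]$. It satisfies $\u-\u^a=O(t^\infty)$ and $\eta\ge t^{2q}/C$. By Lemma \ref{poly} it also satisfies \eqref{b1}--\eqref{b3}.

Since $R^q\le Cr$, \eqref{b2} gives
\[
|\d_x^4\eta|\le C+C_\epsilon R^{2q-2-\epsilon}r^{-2}\le C_\epsilon|x|^{-2/q-\epsilon},\qquad
|\d_x^3\eta_t|\le C+C_\epsilon R^{2q-3-\epsilon}r^{-1}\le C.
\]
So $\eta$ is bounded in $W^{4,p}$ for $p<q/2$, and hence in $C^{3,\alpha}$ for $\alpha<1-2/q$.

The trace of $\Theta$ on $\Gamma$ has $x$-derivative $-\eta_t$, which is bounded in $C^{2,\alpha}$. Schauder's estimate then bounds $\nabla\phi^+$ in $C^{2,\alpha}(\overline{\Omega^+})$. The maximum principle bounds $\nabla\phi^-$ by $\|(V^-,B^-)\|_{L^\infty}$.

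Now return to the original direction of time. The bounds just proved are (iii). Statements (i) and (iv) follow from \eqref{b1}, because $\dot a/a=2q/t$. Statement (ii) follows from Propositions \ref{fixed} and \ref{approx}.
\end{proof}

\appendix
\section{Paradifferential calculus}\label{app}

We use the following standard facts. See \cite{Met}, or the summaries in \cite{AM,ABZ}. Let $M_k^m(a)$ be the supremum of $\langle\xi\rangle^{j-m}\|\d_\xi^ja(\cdot,\xi)\|_{W^{k,\infty}}$ over $|\xi|\ge\frac12$ and over $j$ up to a fixed bound. The paradifferential operator $T_a$ commutes with $P_+$ and annihilates constants.
\begin{enumerate}
\item $T_a$ has order $m$, with norm at most $CM_0^m(a)$.
\item $T_aT_b-T_{ab-i\d_\xi a\,\d_xb}$ has order $m+m'-2$, with norm at most $CM_2^m(a)M_2^{m'}(b)$.
\item $T_a^*-T_{\bar a-i\d_\xi\d_x\bar a}$ has order $m-2$, with norm at most $CM_2^m(a)$.
\item $\|fg-T_fg-T_gf\|_{H^{s+2}}\le C\|f\|_{H^s}\|g\|_{W^{2,\infty}}$ for $s>0$.
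\item (Bony's formula) If $F$ is smooth, $f$ is vector valued and $s\ge2$, then
\[
\|F(f)-T_{F'(f)}f\|_{H^{2s-1}}\le C(\|f\|_{L^\infty})(1+\|f\|_{H^s})^2.
\]
\end{enumerate}

\end{document}
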